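\documentclass[11pt,reqno,a4paper]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Sol}{\mathcal{S}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\1}{\mathbf{1}}

\begin{document}
\title[Mean-field limit for Vlasov-Poisson with $L^1$ data]{Mean-field limit to the Vlasov-Poisson \\ system with $L^1$ data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the Vlasov-Poisson system from Newton's equations for initial distribution functions that are only integrable. The Coulomb force is softened at a length $N^{-1/d+o(1)}$, essentially the mean distance between the $N$ particles. We prove that, almost surely and for all times, every limit point of the particle system is a Lagrangian solution. This holds for all data of finite energy in the three-dimensional repulsive case, and for all data and both signs of the force in two dimensions. Neither regularity nor uniqueness of the limit is needed, and the particles may be correlated initially. The main step is to replace the force field by $o(N/\log N)$ point kicks, which turns almost everywhere estimates on the flow into estimates on the particles.
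\end{abstract}

\keywords{Vlasov-Poisson system, mean-field limit, Lagrangian flows, empirical measures, large deviations}

\maketitle

\section{Introduction}

This paper is concerned with the derivation of the Vlasov-Poisson system
\begin{equation}\label{vlasov}
\partial_t f+v\cdot\nabla_x f+E\cdot\nabla_v f=0,\qquad f(0,\cdot)=f^0,
\end{equation}
\begin{equation}\label{field}
E=K*\rho,\qquad \rho(t,x)=\int_{\R^d}f(t,x,v)\,dv,\qquad K(x)=\frac{\omega}{|S^{d-1}|}\frac{x}{|x|^d},
\end{equation}
from the dynamics of $N$ particles. Here $f^0$ is a probability density of the variable $z=(x,v)\in\R^{2d}$, and the force is repulsive for $\omega=+1$ and attractive for $\omega=-1$. The particles obey
\begin{equation}\label{newton}
\dot x_i=v_i,\qquad \dot v_i=\frac1N\sum_{j=1}^N K_\eps(x_i-x_j),\qquad (x_i,v_i)(0)=z_i,
\end{equation}
where $K_\eps=K*\chi_\eps$ and $\chi_\eps=\eps^{-d}\chi(\cdot/\eps)$. The function $\chi$ is a smooth radial probability density supported in the unit ball, so that $K_\eps(x)=K(x)$ for $|x|\geq\eps$. The question is whether the empirical measure
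\begin{equation}\label{empirical}
\mu_N(t)=\frac1N\sum_{i=1}^N\delta_{(x_i(t),v_i(t))}
\end{equation}
approaches a solution to \eqref{vlasov}-\eqref{field} when $N\to\infty$ and $\eps=\eps_N\to0$.

For Lipschitz forces the answer goes back to \cite{BH,Do}. Applied to $K_\eps$, those estimates require $\eps$ to be larger than a negative power of $\log N$. Cutoffs that are powers of $N$ were reached for forces less singular than $K$ in \cite{HJ,BP}. For the Coulomb force, Lazarovici and Pickl came arbitrarily close to the mean distance between particles. Up to the shape of the cutoff, the following is a special case of their result \cite{LaPi}.

\begin{theorem}
Let $d=3$ and $\eps=N^{-\beta}$ with $0<\beta<1/3$. Let $f^0$ be bounded and compactly supported, and let the $z_i$ be independent with law $f^0$. Then $\mu_N(t)$ converges in probability to $f(t)$, where $f$ is the unique solution with bounded density $\rho$.
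\end{theorem}

For regular solutions the exponent was raised to $7/18$ in \cite{Gr} and to $5/12$ in \cite{FP}. Without cutoff, the limit is known for bounded forces \cite{JW}, for locally square integrable forces \cite{BDJ}, and for monokinetic data \cite{Se}. The Coulomb force in the plane has recently been treated by Duerinckx and Jabin \cite{DJ}; see also \cite{NN}, and \cite{FW} for particles with noise. All these results on singular forces compare the particles with a given solution that is regular enough to be stable.

The Cauchy theory covers a much larger class. Global weak solutions were built in \cite{Ar,DPL}. Bohun, Bouchut and Crippa \cite{BBC} showed that in the repulsive case every $f^0\in L^1$ with finite energy launches a \emph{Lagrangian} solution, transported by a flow defined almost everywhere; see also \cite{ACF}. Such solutions lie far outside the uniqueness classes of \cite{Lo,Mi}, and non-uniqueness in three dimensions is reported in \cite{NU}. To our knowledge they have not been obtained from particles with any cutoff that is a power of $N$. The obstacle is the one pointed out at the end of \cite{BBC}. Flows are stable even when $\rho$ is a measure, but only outside a set of small Lebesgue measure. This says nothing about the $N$ points which carry the mass and generate the field.

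In this paper we remove this obstacle for all cutoffs such that
\begin{equation}\label{cutoff}
\eps_N\to0,\qquad \frac{\log(N\eps_N^d)}{\sqrt{\log N}}\to+\infty .
\end{equation}
This includes $\eps_N=N^{-\beta}$ for all $0<\beta<1/d$. Our main result is Theorem \ref{main}. It states that, almost surely, the particle trajectories form a relatively compact sequence of measures whose limit points are all Lagrangian solutions. For $d=3$ and $\omega=+1$ it applies to every $f^0\in L^1$ with finite energy, which is the class of \cite{BBC} without background charge. For $d=2$ it applies to every $f^0\in L^1$ and to both signs. Theorem \ref{correlated} replaces independence by a bound on the entropy per particle, and shows that any other behaviour has superexponentially small probability. Propagation of chaos for generic integrable data follows in Theorem \ref{generic}. We do not remove the cutoff, and for $d=3$, $\omega=-1$ our result is conditional on an energy bound.

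The proof rests on a counting argument. Along most trajectories, the field of an arbitrary time-dependent density can be replaced by $N/(\log N)^2$ point kicks placed on a grid. There are only $e^{o(N)}$ such families of kicks. Hence the exceptional sets of all possible fields are described by $e^{o(N)}$ fixed sets, and a random sample puts few points in each of them. The kicks are chosen by Maurey's empirical method \cite{Pi}, in the spirit of compression bounds in learning theory. The estimates on flows follow the ideas of \cite{CDL,BC,BBC2,BBC}. We also use that second order equations tolerate Lipschitz constants of logarithmic size, a fact exploited in \cite{BBC2,LaPi,Mi}.

Throughout, $T>0$ is fixed and arbitrary, $B_r$ is the closed ball of $\R^{2d}$ centered at $0$, and $|A|$ is the Lebesgue measure of $A$. Constants $C$ may depend on $d$, $T$ and $\chi$.

\section{Energy of the particle system}

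Let $\rho_N(t)=\frac1N\sum_i\delta_{x_i(t)}$ and $E_N=K_\eps*\rho_N$. When $d=3$, set $\Phi(x)=1/(4\pi|x|)$ and $\Phi_\eps=\Phi*\chi_\eps$, so that $K_\eps=-\omega\nabla\Phi_\eps$. We define
\begin{align}
\En_N(t)&=\frac1N\sum_i|v_i|^2+\frac1{N^2}\sum_{i,j}\Phi_\eps(x_i-x_j),\\
\En(f)&=\iint|v|^2f\,dxdv+\iint\Phi(x-y)\rho(x)\rho(y)\,dxdy .
\end{align}
The last integral equals $\int|E|^2dx$. If $\omega=+1$, then $\En_N$ is twice the total energy and is constant in time. In two dimensions no energy is needed, and we agree that $\En_N=\En=0$.

Since $\Phi$ is superharmonic, we have $\Phi_\eps*\chi_\eps\leq\Phi_\eps\leq\Phi$. The first inequality gives
\begin{equation}\label{fieldenergy}
\frac1N\sum_i|v_i(t)|^2+\int_{\R^3}|E_N(t,x)|^2dx\leq\En_N(t).
\end{equation}
The terms $i=j$ in $\En_N$ contribute $C/(N\eps)$, which tends to $0$ by \eqref{cutoff}. Thus, if the $z_i$ are independent with law $f^0$ and $\En(f^0)<\infty$, the second inequality and the strong law of large numbers for $U$-statistics give
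\begin{equation}\label{initialenergy}
\limsup_{N\to\infty}\En_N(0)\leq\En(f^0)\qquad\text{almost surely.}
\end{equation}
Finally, $\Phi_\eps\geq\Phi\1_{|x|>\delta}$ for $\eps\leq\delta$, and the right-hand side is lower semicontinuous. Therefore, if $\mu_N(t)$ converges narrowly to a density $f(t)$,
\begin{equation}\label{lsc}
\En(f(t))\leq\liminf_{N\to\infty}\En_N(t).
\end{equation}

\section{Regularity of the softened field}

In this section and in Sections \ref{secflows}, \ref{secstab} and \ref{secpush}, the dimension $d\geq2$ and the sign $\omega$ are arbitrary.

\subsection{Bounds on the kernel}

For $0<\eps\leq1/2$ let
\begin{equation}
w_\eps(x)=(\eps+|x|)^{-d}.
\end{equation}
We have $|K_\eps(x)|\leq C(\eps+|x|)^{1-d}$ and $|\nabla K_\eps|\leq Cw_\eps$. It follows that
\begin{equation}\label{twopoint}
|K_\eps(x)-K_\eps(y)|\leq C_0|x-y|\bigl(w_\eps(x)+w_\eps(y)\bigr).
\end{equation}
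Indeed, say $|x|\leq|y|$. If $|x-y|\leq(\eps+|x|)/2$ we use the bound on the gradient, and otherwise the bound on $K_\eps$. The weight varies slowly,
\begin{equation}\label{slow}
w_\eps(y)\leq2^dw_\eps(x)\qquad\text{if }|x-y|\leq\eps,
\end{equation}
and it is integrable up to a logarithm,
\begin{equation}\label{logbound}
\sup_y\int_{|x|\leq R}w_\eps(x-y)\,dx\leq C_R|\log\eps| .
\end{equation}
With the convention $K_0=K$, we also have
\begin{equation}\label{L1diff}
\|K_\eps-K_\delta\|_{L^1(\R^d)}\leq C\delta\qquad\text{for }0\leq\eps\leq\delta,
\end{equation}
because the two kernels agree for $|x|\geq\delta$.

\subsection{Sources}

A \emph{history} is a Borel family $\rho=(\rho_t)_{0\leq t\leq T}$ of nonnegative measures on $\R^d$ of mass at most $1$. No regularity in time is assumed. We identify $\rho$ with the measure $\rho_t(dy)\,dt$. A \emph{source} $\nu$ is either a history or a finite sum of positive point masses on $[0,T]\times\R^d$.

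For $\eps>0$ and $z=(x,v)$, we denote by $Z_{\eps,\nu}(\cdot,z)=(X_{\eps,\nu},V_{\eps,\nu})(\cdot,z)$ the unique solution to
\begin{equation}\label{traj}
X(t)=x+\int_0^tV(s)\,ds,\qquad V(t)=v+\int_{[0,t]\times\R^d}K_\eps(X(s)-y)\,d\nu(s,y).
\end{equation}
If $\nu$ is a history, $Z_{\eps,\nu}$ is a classical flow and preserves the Lebesgue measure. For fixed $\eps$ these flows are bounded and Lipschitz on $[0,T]\times B_R$, uniformly with respect to the history. The solution to \eqref{newton} is
\begin{equation}\label{particles}
(x_i,v_i)(t)=Z_{\eps,\rho_N}(t,z_i).
\end{equation}
If $\nu$ is a sum of point masses, \eqref{traj} describes free flights separated by finitely many jumps of the velocity.

The Lipschitz constant of the field, integrated along a curve $X$, is controlled by
\begin{equation}
W_\eps[\nu,X](t)=\int_{[0,t]\times\R^d}w_\eps(X(s)-y)\,d\nu(s,y).
\end{equation}

\section{Lagrangian flows and Lagrangian solutions}\label{secflows}

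Let $\Gamma=C([0,T];\R^{2d})$, and let $\|\cdot\|$ be the supremum norm on $[0,T]$. We regard a flow as a map from $\R^{2d}$ to $\Gamma$.

\begin{defin}
Let $\rho$ be a history and $\eps\geq0$. A Borel map $Z=(X,V):\R^{2d}\to\Gamma$ is a \emph{regular Lagrangian flow} of $K_\eps*\rho$ if
\begin{itemize}
\item[(1)] for a.e. $z$ the curve $Z(\cdot,z)$ is absolutely continuous, starts at $z$, and satisfies $\dot X=V$, $\dot V=(K_\eps*\rho_t)(X)$;
\item[(2)] $|Z(t,\cdot)^{-1}(A)|\leq|A|$ for all $t$ and all Borel sets $A$.
\end{itemize}
Its sublevels are the sets $G_R(Z)=\{z:\|Z(\cdot,z)\|\leq R\}$.
\end{defin}

By (2), for every Borel function $k\geq0$ on $\R^d$,
\begin{equation}\label{liouville}
\int_{\R^{2d}}\int_0^T\1_{|Z(t,z)|\leq R}\,(k*\rho_t)(X(t,z))\,dtdz\leq CR^d\sup_y\int_{|x|\leq R}k(x-y)\,dx .
\end{equation}

\begin{defin}\label{lagrangian}
A \emph{Lagrangian solution} with initial datum $f^0$ is a couple $(f,Z)$ such that $f(t)$ is the push forward of $f^0$ by $Z(t,\cdot)$ for all $t$, and $Z$ is a regular Lagrangian flow of $K*\rho$ with $\rho=\int f\,dv$. We denote by $\Sol_A(f^0)$ the set of the probability measures $Z_\#f^0$ on $\Gamma$, where $(f,Z)$ ranges over the Lagrangian solutions with datum $f^0$ such that $\En(f(t))\leq A$ for all $t$.
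\end{defin}

For $d=3$, $\omega=+1$ and bounded energy, these are the solutions of \cite[Definition 7.3]{BBC}. Indeed $\dot X=V$ gives the continuity equation with current $\int vf\,dv$, so the field satisfies the assumptions made there. By Proposition \ref{limitflow} below, $Z$ coincides with the invertible flow of \cite{BBC}. In particular $f$ is then renormalized and belongs to $C([0,T];L^1)$.

\section{Stability estimates for the flows}\label{secstab}

\begin{lemma}\label{gronwall}
Let $\tau\leq T$, let $\lambda$ be a nonnegative measure on $[0,\tau]$ of mass at most $\Lambda$, and let $\xi\geq0$ be a continuous function such that
\[
\xi(t)\leq a+\int_{[0,t]}(t-s)\,\xi(s)\,d\lambda(s)\qquad\text{for }t\leq\tau .
\]
Then $\xi\leq a\exp(2\sqrt{T\Lambda})$ on $[0,\tau]$.
\end{lemma}

\begin{proof}
We iterate the inequality. The term of order $k$ is $a$ times the integral of $(t-s_1)(s_1-s_2)\cdots(s_{k-1}-s_k)$ over $\{t>s_1>\dots>s_k\geq0\}$ with respect to $\lambda^{\otimes k}$. The product is at most $(T/k)^k\leq T^k/k!$, and the domain has measure at most $\Lambda^k/k!$. The remainder tends to $0$ for the same reason, and $\sum_k(T\Lambda)^k/(k!)^2\leq\exp(2\sqrt{T\Lambda})$.
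\end{proof}

The next lemma compares an approximate trajectory with the exact one. In case (ii) nothing is assumed along the exact trajectory.

\begin{lemma}\label{compare}
There is a constant $C_1$ with the following property. Let $\nu$ be a source, $\eps>0$, $\Lambda\geq1$, and let $Z=(X,V)$ be a curve on $[0,\tau]$ such that $X(t)=x+\int_0^tV$ and
\[
\Bigl|V(t)-v-\int_{[0,t]\times\R^d}K_\eps(X(s)-y)\,d\nu(s,y)\Bigr|\leq a,\qquad W_\eps[\nu,X](\tau)\leq\Lambda .
\]
Let $\bar Z=(\bar X,\bar V)=Z_{\eps,\nu}(\cdot,x,v)$, and assume either
\[
\text{\rm(i)}\quad W_\eps[\nu,\bar X](\tau)\leq2^d\Lambda,\qquad\text{or}\qquad\text{\rm(ii)}\quad ae^{C_1\sqrt\Lambda}<\eps .
\]
Then $|Z-\bar Z|\leq ae^{C_1\sqrt\Lambda}$ on $[0,\tau]$.
\end{lemma}

\begin{proof}
Assume (i). Let $\lambda$ be the time marginal of the measure
\[
C_0\bigl(w_\eps(X(s)-y)+w_\eps(\bar X(s)-y)\bigr)\,d\nu(s,y).
\]
Its mass on $[0,\tau]$ is at most $C\Lambda$. With $\xi=|X-\bar X|$, estimate \eqref{twopoint} gives
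\[
|V(t)-\bar V(t)|\leq a+\int_{[0,t]}\xi\,d\lambda,\qquad \xi(t)\leq aT+\int_{[0,t]}(t-s)\,\xi(s)\,d\lambda(s).
\]
By Lemma \ref{gronwall}, $|Z-\bar Z|\leq a+(1+C\Lambda)aTe^{C\sqrt\Lambda}$, which determines $C_1$.

Assume (ii), and let $\tau'\leq\tau$ be the largest time such that $\xi\leq\eps$ on $[0,\tau']$. By \eqref{slow}, (i) holds with $\tau'$ in place of $\tau$. Hence $\xi<\eps$ on $[0,\tau']$, and $\tau'=\tau$ since $\xi$ is continuous.
\end{proof}

We deduce that a flow is close in measure to the flow of the mollified field, uniformly with respect to the history. This is a quantitative form, for the kernel $K$, of the stability proved in \cite{BBC2}.

\begin{propos}\label{stability}
For $R\geq1$ there are $\delta_R>0$ and $C_R$ such that the following holds. Let $\rho$ be a history, let $0<\delta\leq\delta_R$ and $0\leq\eps\leq\delta$, and let $Z$ be a regular Lagrangian flow of $K_\eps*\rho$. Then
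\begin{equation}
\Bigl|\bigl(G_R(Z)\cup G_R(Z_{\delta,\rho})\bigr)\cap\bigl\{\|Z-Z_{\delta,\rho}\|>\delta^{1/4}\bigr\}\Bigr|\leq C_R|\log\delta|^{-1/2}.
\end{equation}
\end{propos}

\begin{proof}
For $z\in B_R$, let $\tau(z)$ be the first time at which $|Z|$ or $|Z_{\delta,\rho}|$ reaches $R+1$, with $\tau=T$ if there is none. Set
\[
a(z)=\int_0^\tau\bigl(|K_\eps-K_\delta|*\rho_t\bigr)(X(t,z))\,dt,\qquad
\ell(z)=W_\delta[\rho,X](\tau)+W_\delta[\rho,X_{\delta,\rho}](\tau).
\]
By \eqref{liouville}, \eqref{L1diff} and \eqref{logbound}, we have $\int_{B_R}a\leq C_R\delta$ and $\int_{B_R}\ell\leq C_R|\log\delta|$. Thus, outside a set of measure $C_R|\log\delta|^{-1/2}$, we have $a\leq\delta^{1/2}$ and $\ell\leq|\log\delta|^{3/2}$. For such $z$, Lemma \ref{compare}(i) with the kernel $K_\delta$ gives
\[
|Z-Z_{\delta,\rho}|\leq\delta^{1/2}\exp\bigl(C_1|\log\delta|^{3/4}\bigr)\leq\delta^{1/4}<1\qquad\text{on }[0,\tau],
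\]
when $\delta$ is small. If one of the two trajectories stays in $B_R$, this forces $\tau=T$.
\end{proof}

\begin{propos}\label{limitflow}
Let $\rho$ be a history. Up to null sets, $K*\rho$ has at most one regular Lagrangian flow. If
\begin{equation}\label{noescape}
\lim_{R\to\infty}\limsup_{\delta\to0}|B_r\setminus G_R(Z_{\delta,\rho})|=0\qquad\text{for all }r>0,
\end{equation}
then this flow exists, and $Z_{\delta,\rho}$ converges to it locally in measure as $\delta\to0$.
\end{propos}

\begin{proof}
The sublevels of a flow $Z$ exhaust $\R^{2d}$. By Proposition \ref{stability} with $\eps=0$, any regular Lagrangian flow is therefore the limit of $Z_{\delta,\rho}$, which proves uniqueness.

Under \eqref{noescape}, the same proposition shows that $Z_{\delta,\rho}$ is Cauchy locally in measure, with values in $\Gamma$. Let $Z$ be the limit. It satisfies $Z(0,z)=z$ and $\dot X=V$, and property (2) follows from Fatou's lemma. Define the continuous functional
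\[
\Delta_\delta(X,V)=\sup_{t\leq T}\Bigl|V(t)-V(0)-\int_0^t(K_\delta*\rho_s)(X(s))\,ds\Bigr|
\]
on $\Gamma$. For $0<\eps\leq\delta$, the integral of $\Delta_\delta(Z_{\eps,\rho})$ over $G_{R+1}(Z_{\eps,\rho})$ is at most $C_R\delta$, by \eqref{liouville} and \eqref{L1diff}. Letting $\eps\to0$ and using Fatou's lemma, we get $\int_{G_R(Z)}\Delta_\delta(Z)\,dz\leq C_R\delta$. By \eqref{liouville}, $|K|*\rho$ is integrable along a.e. trajectory of $Z$, and replacing $K_\delta$ by $K$ changes the last integral by at most $C_R\delta$. Since $\delta$ and $R$ are arbitrary, (1) holds.
\end{proof}

\section{Decay of the superlevels}

To obtain \eqref{noescape} we must show that few trajectories reach large velocities. The following lemma is a dyadic version of the argument of \cite[Proposition 6.3]{BBC}; see also \cite{ACF}.

\begin{lemma}\label{superlemma}
Let $Z=Z_{\eps,\rho}$ for a history $\rho$, and let $r>0$. Let $q\geq1$ be a locally Lipschitz function of $(t,x,v)$ such that $|v|^{d-1}\leq4q$. Assume that along the trajectories
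\begin{equation}
\Bigl|\frac{dq}{dt}\Bigr|\leq\bigl(|\cdot|^{1-d}*\lambda_t\bigr)(x)+q\,b(t,x,v),
\end{equation}
for some measures $\lambda_t\geq0$ and some function $b\geq0$. Assume also that $\lambda_t(\R^d)$, $\int_{Z(t,B_r)}b(t,z)\,dz$ and $\int_{B_r}\log q(0,z)\,dz$ are bounded by $A'$. Then
\begin{equation}\label{superlevel}
|B_r\setminus G_R(Z)|\leq C_{r,A'}(\log R)^{-1/d}\qquad\text{for }R\geq2 .
\end{equation}
\end{lemma}

\begin{proof}
For $k\geq0$, let $u_k(t,x)$ be the measure of the set of velocities $v$ such that $(x,v)\in Z(t,B_r)$ and $2^k\leq q<2^{k+1}$. Let $a_k(t)=\int u_k\,dx$. Then $u_k\leq C2^{kd/(d-1)}$ and $\sum_ka_k=|B_r|$. Splitting the integral at the optimal radius around $y$, we find
\[
\int u_k(t,x)|x-y|^{1-d}dx\leq C\|u_k\|_{L^\infty}^{1-1/d}a_k^{1/d}\leq C2^ka_k^{1/d}.
\]
Since $Z$ preserves the measure, we get for all integers $n\geq1$
\begin{align*}
\int_{B_r}\sup_{t\leq T}\log\min\bigl\{q(t,Z(t,z)),2^n\bigr\}\,dz
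&\leq A'+TA'+CA'\int_0^T\sum_{k<n}a_k^{1/d}\,dt\\
&\leq C_{r,A'}\,n^{1-1/d}.
\end{align*}
Thus $q$ stays below $2^n$ for all $z\in B_r$ outside a set of measure $C_{r,A'}n^{-1/d}$. For these $z$ we have $|V|\leq2^{n+2}$, hence $\|Z\|\leq r+(1+T)2^{n+2}$.
\end{proof}

\subsection{Two space dimensions}

\begin{propos}\label{super2}
If $d=2$, then \eqref{superlevel} holds for every history and every $\eps$, with a constant depending only on $r$.
\end{propos}

\begin{proof}
We apply Lemma \ref{superlemma} with $q=1+|v|$, $\lambda_t=C\rho_t$ and $b=0$.
\end{proof}

\subsection{Three space dimensions}

\begin{propos}\label{super3}
Let $d=3$ and $\omega=\pm1$, and consider a solution to \eqref{newton} such that $\En_N\leq A$ on $[0,T]$. Then $Z_{\eps,\rho_N}$ satisfies \eqref{superlevel}, with a constant depending only on $r$ and $A$.
\end{propos}

\begin{proof}
Let $U=\omega\Phi_\eps*\rho_N$, so that $E_N=-\nabla U$. By \eqref{fieldenergy} and the Sobolev inequality, $\|E_N(t)\|_{L^2}+\|U(t)\|_{L^6}\leq C\sqrt A$. Moreover $|\partial_tU|\leq|\cdot|^{-2}*\lambda_t$, where $\lambda_t=\frac CN\sum_j|v_j|\delta_{x_j}$ has mass at most $C\sqrt A$. We take
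\[
q=1+\max\bigl\{|v|^2/2+U,\ |U|\bigr\}.
\]
Then $|v|^2\leq4q$, and $\log q(0,\cdot)\leq|v|^2/2+|U(0,\cdot)|$ has a bounded integral over $B_r$. Along trajectories the derivative of $|v|^2/2+U$ is $\partial_tU$, and the maximum can equal $|U|$ only where $|v|^2\leq4|U|$. Hence
\[
\Bigl|\frac{dq}{dt}\Bigr|\leq|\partial_tU|+qb,\qquad b=q^{-1}|v||E_N|\1_{|v|^2\leq4|U|}.
\]
Where $|U|\leq1$ we have $b\leq2|E_N|\1_{|v|\leq2}$, whose integral over a set of measure $|B_r|$ is at most $C|B_r|^{1/2}\|E_N\|_{L^2}$. Where $|U|>1$ we have $\int b\,dv\leq C|U||E_N|\leq C|U|^3|E_N|$, whose integral in $x$ is at most $C\|U\|_{L^6}^3\|E_N\|_{L^2}$. Thus Lemma \ref{superlemma} applies.
\end{proof}

\section{Push forward of empirical measures}\label{secpush}

We now show that Proposition \ref{stability} remains true when the Lebesgue measure is replaced by the empirical measure of a random sample, simultaneously for all histories. From here on $\eps=\eps_N$ satisfies \eqref{cutoff} and $N$ is large. In particular $N^{-1/d}\leq\eps\leq1/2$.

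\subsection{Replacing the field by finitely many kicks}

Set
\[
n=\bigl\lfloor N/(\log N)^2\bigr\rfloor,\qquad h=N^{-2},\qquad Q=[-1/h,1/h]^d .
\]
Let $\Sigma_N$ be the set of sources
\[
\sigma=\frac Tn\sum_{k=1}^n\delta_{(s_k,y_k)},\qquad s_k\in h\mathbb{Z}\cap[0,T],\quad y_k\in h\mathbb{Z}^d\cap Q .
\]
Its cardinality satisfies
\begin{equation}\label{count}
\log\#\Sigma_N\leq Cn\log N=o(N).
\end{equation}

Let $\rho$ be a history and $Z=(X,V)=Z_{\eps,\rho}$. Given a radius $R$ and a level $\Lambda$, we define for $z\in B_R$
\begin{equation}\label{stop}
\tau(z)=\inf\bigl\{t\leq T:\ |Z(t,z)|\geq R\ \text{ or }\ W_\eps[\rho,X(\cdot,z)](t)\geq\Lambda\bigr\},
\end{equation}
with $\tau(z)=T$ if the set is empty.

\begin{defin}
A source $\sigma\in\Sigma_N$ \emph{tracks} the point $z\in B_R$ if
\begin{equation}\label{track}
\sup_{t\leq\tau(z)}|Z(t,z)-Z_{\eps,\sigma}(t,z)|\leq\eps,\qquad
\bigl|W_\eps[\sigma,X](\tau)-W_\eps[\rho,X](\tau)\bigr|\leq1 .
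\end{equation}
\end{defin}

\begin{propos}\label{kicks}
Let $R\geq1$ and $M\geq1$ be fixed. There is a sequence $\alpha_N\to0$ with the following property. For every level $0<\Lambda\leq M\log N$, every history $\rho$ of probability measures, and every finite measure $\pi\geq0$ on $B_R$, some $\sigma\in\Sigma_N$ tracks all points of $B_R$ outside a set of $\pi$-measure at most $\alpha_N\pi(B_R)$.
\end{propos}

\begin{proof}
We choose $\sigma$ at random, and we show that each fixed $z\in B_R$ is tracked with probability at least $1-\alpha_N$. The result then follows by integrating with respect to $\pi$. Constants may depend on $R$ and $M$.

Step 1.) (The random source)
\\
Let $(s_k,y_k)$, $1\leq k\leq n$, be independent with law $T^{-1}\rho_s(dy)\,ds$. Denote by $\hat s$ the largest element of $h\mathbb{Z}$ not exceeding $s$, and by $\hat y$ a point of $h\mathbb{Z}^d\cap Q$ nearest to $y$. We take
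\[
\sigma=\frac Tn\sum_{k=1}^n\delta_{(\hat s_k,\hat y_k)}.
\]
Fix $z\in B_R$. The curve $X=X(\cdot,z)$ and the time $\tau=\tau(z)$ are not random. On $[0,\tau]$ we have $|X|\leq R$, $|V|\leq R$ and $W_\eps[\rho,X]\leq\Lambda$.

Let $\phi$ be either $w_\eps$ or a component of $K_\eps/\eps$. Since $d\geq2$, in both cases
\begin{equation}\label{phi}
|\phi|\leq C\eps^{-d},\qquad|\nabla\phi|\leq C\eps^{-d-1},\qquad\phi^2\leq C\eps^{-d}w_\eps,
\end{equation}
and $|\phi(x)|\leq C/(\eps|x|)$ for $|x|\geq1$. For $t\leq\tau$ we compare
\[
I(t)=\int_0^t\!\!\int\phi(X(s)-y)\,\rho_s(dy)\,ds,\qquad
I_\sigma(t)=\frac Tn\sum_{k=1}^n\1_{\hat s_k\leq t}\,\phi(X(\hat s_k)-\hat y_k).
\]

Step 2.) (Rounding error)
\\
We have
\[
\EE I_\sigma(t)=\int_0^T\!\!\int\1_{\hat s\leq t}\,\phi(X(\hat s)-\hat y)\,\rho_s(dy)\,ds .
\]
If $s\leq t$ and $y\in Q$, rounding moves the argument of $\phi$ by at most $(R+\sqrt d)h$. If $s\leq t$ and $y\notin Q$, then $|y|\geq1/h$ and $|\hat y|\geq1/h$, so both values of $\phi$ are bounded by $Ch/\eps$. Finally, the times with $\hat s\leq t<s$ form a set of length at most $h$. By \eqref{phi} and $\eps\geq N^{-1/d}$,
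\begin{equation}\label{bias}
|\EE I_\sigma(t)-I(t)|\leq Ch\eps^{-d-1}\leq CN^{-1/2}.
\end{equation}
In particular $\EE W_\eps[\sigma,X](\tau)\leq\Lambda+1$.

Step 3.) (Sampling error)
\\
Let $Y_k=\frac Tn\1_{\hat s_k\leq\tau}\,\phi(X(\hat s_k)-\hat y_k)$, and let $\varsigma_k$ be independent random signs, independent of the sample. By symmetrization,
\[
\EE\sup_{t\leq\tau}|I_\sigma(t)-\EE I_\sigma(t)|\leq2\,\EE\sup_{t\leq\tau}\Bigl|\sum_k\varsigma_k\1_{\hat s_k\leq t}Y_k\Bigr| .
\]
We condition on the sample and order it by increasing times. The sums on the right are then partial sums of independent centered variables. By Doob's inequality, the right-hand side is at most $4(\EE\sum_kY_k^2)^{1/2}$. The last bound in \eqref{phi} gives
\[
\EE\sum_kY_k^2\leq\frac{C}{n\eps^d}\,\EE W_\eps[\sigma,X](\tau)\leq\frac{C\log N}{n\eps^d}.
\]
Set $\theta=(n\eps^d)^{-1/4}$. Since $N^{-1/2}\leq\theta^2$, we obtain with \eqref{bias}
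\begin{equation}\label{sampling}
\EE\sup_{t\leq\tau}|I_\sigma(t)-I(t)|\leq C\theta^2\sqrt{\log N}.
\end{equation}

Step 4.) (Tracking)
\\
Assumption \eqref{cutoff} implies that
\begin{equation}\label{theta}
\theta\,e^{c\sqrt{\log N}}\to0\qquad\text{for every constant }c .
\end{equation}
By \eqref{sampling}, outside an event of probability $\alpha_N=C\theta\sqrt{\log N}\to0$, we have $|I_\sigma-I|\leq\theta\leq1$ on $[0,\tau]$ for all $d+1$ choices of $\phi$. The choice $\phi=w_\eps$ gives the second inequality in \eqref{track}, and $W_\eps[\sigma,X](\tau)\leq\Lambda+1$. The other choices show that $Z(\cdot,z)$ satisfies the hypothesis of Lemma \ref{compare} for the source $\sigma$, with $a=\sqrt d\,\theta\eps$. By \eqref{theta}, $a\exp(C_1\sqrt{\Lambda+1})<\eps$ for large $N$. Case (ii) of the lemma gives the first inequality in \eqref{track}.
\end{proof}

\subsection{Stability at the sample points}

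For a configuration $(z_1,\dots,z_N)$ we write $\mu_N^0=\frac1N\sum_i\delta_{z_i}$. In the next theorem the history is allowed to depend on the configuration in any way.

\begin{theorem}\label{key}
Let $m$ be a probability density on $\R^{2d}$, and let $L>0$, $R\geq1$, $0<\gamma\leq1$. There exist $\delta\in(0,\gamma]$ and, for all large $N$, Borel sets $\Omega_N\subset\R^{2dN}$ with $m^{\otimes N}(\Omega_N^c)\leq e^{-LN}$, such that
\begin{equation}\label{keyest}
\mu_N^0\Bigl(G_R(Z_{\delta,\rho})\cap\bigl\{\|Z_{\eps,\rho}-Z_{\delta,\rho}\|>\gamma\bigr\}\Bigr)\leq\gamma
\end{equation}
for every configuration in $\Omega_N$ and every history $\rho$ of probability measures.
\end{theorem}

\begin{proof}
Step 1.) (Choice of the constants)
\\
Choose $0<p\leq\gamma/2$ such that $2(2p)^{\gamma/2}\leq e^{-L-1}$. Choose $\kappa>0$ such that $|A|\leq2\kappa$ implies $m(A)\leq p$. By Proposition \ref{stability}, we can fix $\delta\leq\gamma$ such that, for all histories and all $\eps\leq\delta$,
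\begin{equation}\label{exc1}
\bigl|G_{R+2}(Z_{\delta,\rho})\cap\{\|Z_{\eps,\rho}-Z_{\delta,\rho}\|>\gamma/5\}\bigr|\leq\kappa .
\end{equation}
By \eqref{liouville} and \eqref{logbound}, there is $M\geq1$ independent of $N$ and $\rho$ such that $\Lambda_0=M\log N$ satisfies
\begin{equation}\label{exc2}
\bigl|G_{R+3}(Z_{\eps,\rho})\cap\{W_\eps[\rho,X_{\eps,\rho}](T)>\Lambda_0\}\bigr|\leq\kappa .
\end{equation}
We set $\Lambda_1=2^d(\Lambda_0+1)$ and $\Lambda_2=2^d\Lambda_1+2$. By Ascoli's theorem there is a finite set $\mathcal N$ of continuous maps $\Psi:B_R\to\Gamma$ such that every $Z_{\delta,\rho}$ is within $\gamma/5$ of one of them, uniformly on $B_R$. This set does not depend on $N$. We take $N$ so large that $\eps\leq\min\{\delta,\gamma/5\}$.

Step 2.) (The set $\Omega_N$)
\\
For $\sigma\in\Sigma_N$ and $\Psi\in\mathcal N$, let $D(\sigma,\Psi)$ be the set of $z\in B_R$ with $\|\Psi(z)\|\leq R+1$ for which at least one of the inequalities
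\begin{equation}\label{good}
\|Z_{\eps,\sigma}(\cdot,z)-\Psi(z)\|\leq3\gamma/5,\qquad W_\eps[\sigma,X_{\eps,\sigma}(\cdot,z)](T)\leq\Lambda_1
\end{equation}
fails. These sets depend neither on a configuration nor on a history. Let $\Omega_N$ be the set of configurations such that
\begin{equation}\label{defomega}
\mu_N^0(D(\sigma,\Psi))\leq\gamma/2\qquad\text{for all }(\sigma,\Psi)\text{ with }m(D(\sigma,\Psi))\leq2p .
\end{equation}
For one such couple, the probability that more than $\gamma N/2$ of the points lie in $D(\sigma,\Psi)$ is at most $2^N(2p)^{\gamma N/2}\leq e^{-(L+1)N}$. By \eqref{count}, for large $N$,
\[
m^{\otimes N}(\Omega_N^c)\leq\#\mathcal N\;\#\Sigma_N\;e^{-(L+1)N}\leq e^{-LN}.
\]

Step 3.) (From the history to the kicks)
\\
Fix a configuration in $\Omega_N$ and a history $\rho$, and write $Z=(X,V)=Z_{\eps,\rho}$. Choose $\Psi\in\mathcal N$ within $\gamma/5$ of $Z_{\delta,\rho}$. We apply Proposition \ref{kicks} with the radius $R+4$, the level $\Lambda_2$, and the restriction of $m+\mu_N^0$ to $B_R$. For large $N$ we get $\sigma\in\Sigma_N$ such that the set $\mathcal U$ of untracked points of $B_R$ satisfies
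\begin{equation}\label{untracked}
m(\mathcal U)+\mu_N^0(\mathcal U)\leq p .
\end{equation}
Let $D=D(\sigma,\Psi)$. We claim that $m(D)\leq2p$.

Let $z\in B_R\setminus\mathcal U$ satisfy $\|\Psi(z)\|\leq R+1$, and assume that $z$ lies in neither of the sets in \eqref{exc1} and \eqref{exc2}. Then $\|Z_{\delta,\rho}\|\leq R+2$, so $\|Z-Z_{\delta,\rho}\|\leq\gamma/5$. Hence $\|Z\|\leq R+3$, and $W_\eps[\rho,X](T)\leq\Lambda_0$. It follows that $\tau(z)=T$. By \eqref{track} and \eqref{slow},
\[
\|Z_{\eps,\sigma}-\Psi\|\leq\eps+2\gamma/5,\qquad W_\eps[\sigma,X_{\eps,\sigma}](T)\leq2^dW_\eps[\sigma,X](T)\leq\Lambda_1 .
\]
Thus $z\notin D$. We have shown that $D$ is contained in the union of $\mathcal U$ and of a set of Lebesgue measure at most $2\kappa$, which proves the claim. By \eqref{defomega} and \eqref{untracked}, we deduce that $\mu_N^0(D\cup\mathcal U)\leq\gamma$.

Step 4.) (From the kicks back to the history)
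\\
Let $z\in G_R(Z_{\delta,\rho})$ with $z\notin D\cup\mathcal U$. Then $\|\Psi(z)\|\leq R+1$, so both inequalities in \eqref{good} hold. By \eqref{track} and \eqref{slow}, at the time $\tau=\tau(z)$ we have
\[
|Z(\tau,z)|\leq R+2,\qquad W_\eps[\rho,X](\tau)\leq1+2^dW_\eps[\sigma,X_{\eps,\sigma}](\tau)\leq1+2^d\Lambda_1<\Lambda_2 .
\]
Both quantities are continuous in time, and neither has reached its threshold in \eqref{stop}. Therefore $\tau=T$, and
\[
\|Z-Z_{\delta,\rho}\|\leq\|Z-Z_{\eps,\sigma}\|+\|Z_{\eps,\sigma}-\Psi\|+\|\Psi-Z_{\delta,\rho}\|\leq\gamma .
\]
This proves \eqref{keyest}.
\end{proof}

\section{The mean-field limit}

In this section $d=2$ or $3$, and \eqref{cutoff} holds. The empirical measure of the trajectories of \eqref{newton} is the probability measure on $\Gamma$
\begin{equation}
\eta_N=\frac1N\sum_{i=1}^N\delta_{(x_i(\cdot),v_i(\cdot))}=(Z_{\eps,\rho_N})_\#\mu_N^0 .
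\end{equation}
Narrow convergence of $\eta_N$ implies that of $\mu_N(t)$ for every $t$. On $\Gamma$ and on $\R^{2d}$ we metrize narrow convergence by
\[
\dist(\eta,\eta')=\sup\Bigl\{\int\varphi\,d(\eta-\eta'):\ 0\leq\varphi\leq1,\ \mathrm{Lip}(\varphi)\leq1\Bigr\}.
\]

\subsection{Compactness}

\begin{theorem}\label{compactness}
Let $\omega=\pm1$, let $m$ be a probability density on $\R^{2d}$, and let $L>0$. There are Borel sets $\Omega_N\subset\R^{2dN}$ with $m^{\otimes N}(\Omega_N^c)\leq e^{-LN}$ and with the following property. Consider initial configurations in $\Omega_N$, along a sequence $N\to\infty$, such that $\mu_N^0$ converges narrowly to a probability density $f^0$ and $\sup_N\sup_{t\leq T}\En_N(t)<\infty$. Then, along a subsequence, $\eta_N$ converges narrowly to $Z_\#f^0$, where $(f,Z)$ is a Lagrangian solution with initial datum $f^0$ that satisfies \eqref{lsc}.
\end{theorem}

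\begin{proof}
Step 1.) (Admissible configurations)
\\
For each integer $j\geq1$ we apply Theorem \ref{key} with $L+j$, $R=j$ and $\gamma=1/j$. We get $\delta_j\leq1/j$ and sets $\Omega_{N,j}$ defined for $N\geq N_j$. Let $\Omega_N$ be the intersection of the $\Omega_{N,j}$ with $N_j\leq N$. Its complement has measure at most $\sum_{j\geq1}e^{-(L+j)N}\leq e^{-LN}$.

Step 2.) (Convergence of the mollified flows)
\\
After extraction, $\rho_N$ converges to a history $\rho$ in the weak-$*$ topology of the dual of $L^1((0,T);C_0(\R^d))$. Fix $\delta>0$. The flows $Z_{\delta,\rho_N}$ are locally equi-Lipschitz. For every continuous curve $X$, the function $\1_{s\leq t}K_\delta(X(s)-y)$ is an admissible test function, so we can pass to the limit in \eqref{traj}. Hence
\begin{equation}\label{locunif}
Z_{\delta,\rho_N}\to Z_{\delta,\rho}\qquad\text{locally uniformly.}
\end{equation}

Step 3.) (The limit flow)
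\\
By Propositions \ref{super2} and \ref{super3}, the flows $Z_{\eps,\rho_N}$ satisfy \eqref{superlevel} uniformly in $N$. Together with Proposition \ref{stability} and \eqref{locunif}, this gives for $R\geq2$ and $\delta\leq\delta_R$
\[
|B_r\setminus G_{R+2}(Z_{\delta,\rho})|\leq C_r(\log R)^{-1/d}+C_R|\log\delta|^{-1/2}.
\]
Thus \eqref{noescape} holds. By Proposition \ref{limitflow}, $Z_{\delta,\rho}$ converges locally in measure to the regular Lagrangian flow $Z$ of $K*\rho$.

Step 4.) (Convergence of the trajectories)
\\
Set
\[
\eta_N^j=(Z_{\delta_j,\rho_N})_\#\mu_N^0,\qquad\eta^j=(Z_{\delta_j,\rho})_\#f^0,\qquad\eta=Z_\#f^0 .
\]
By \eqref{locunif}, $\eta_N^j\to\eta^j$ as $N\to\infty$. By Step 3, and since $f^0\in L^1$, $\eta^j\to\eta$ as $j\to\infty$. For $N\geq N_j$ we use \eqref{keyest} with the history $\rho_N$ generated by the particles themselves. In view of \eqref{particles}, it gives
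\[
\dist(\eta_N,\eta_N^j)\leq\frac2j+\eta_N^j\bigl(\{\zeta\in\Gamma:\|\zeta\|\geq j\}\bigr).
\]
The last set is closed, so
\[
\limsup_{N\to\infty}\dist(\eta_N,\eta)\leq\frac2j+\eta^j\bigl(\{\|\zeta\|\geq j\}\bigr)+\dist(\eta^j,\eta).
\]
The sequence $\eta^j$ is tight, hence the right-hand side tends to $0$ as $j\to\infty$. Therefore $\eta_N\to\eta$.

Let $f(t)$ be the push forward of $f^0$ by $Z(t,\cdot)$, which is a density by property (2). We have $\mu_N(t)\to f(t)$ for all $t$. This identifies $\rho_t=\int f(t)\,dv$ for a.e. $t$, so $(f,Z)$ is a Lagrangian solution. It also gives \eqref{lsc}.
\end{proof}

\subsection{Convergence to Lagrangian solutions}

We can now state our main result.

\begin{theorem}\label{main}
Let $f^0\in L^1(\R^{2d})$ be a probability density. Assume either that $d=2$ and $\omega=\pm1$, or that $d=3$, $\omega=+1$ and
\begin{equation}
\iint|v|^2f^0\,dxdv+\int|E^0|^2dx<\infty,
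\end{equation}
where $E^0$ is the field of $f^0$. Let $\eps_N$ satisfy \eqref{cutoff}, and let $z_1,z_2,\dots$ be independent with law $f^0$. Then, almost surely, the sequence $\eta_N$ is narrowly relatively compact. Each of its limit points is of the form $Z_\#f^0$, where $(f,Z)$ is a Lagrangian solution to the Vlasov-Poisson system with initial datum $f^0$. If $d=3$, this solution satisfies for all $t$
\begin{equation}
\iint|v|^2f(t)\,dxdv+\int|E(t)|^2dx\leq\iint|v|^2f^0\,dxdv+\int|E^0|^2dx .
\end{equation}
\end{theorem}

\begin{proof}
We take $m=f^0$ and $L=1$ in Theorem \ref{compactness}. By the Borel-Cantelli lemma, almost surely $(z_1,\dots,z_N)\in\Omega_N$ for all large $N$. Almost surely $\mu_N^0\to f^0$ narrowly as well. When $d=3$, $\En_N$ is constant in time and satisfies \eqref{initialenergy}. Thus Theorem \ref{compactness} applies to every subsequence.
\end{proof}

Since $T$ is arbitrary, a diagonal extraction gives the same statement on $[0,\infty)$.

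The constant $L$ in Theorem \ref{compactness} is arbitrary, and this allows us to drop independence. We write $H(F\,|\,G)=\int F\log(F/G)$ for the relative entropy. We denote by $\mathcal B_{N,A}$ the event $\{\sup_{t\leq T}\En_N(t)\leq A\}$. For $d=2$ it always holds, and for $d=3$, $\omega=+1$ it is a condition on the initial energy only.

\begin{theorem}\label{correlated}
Let $d=2$ or $3$, $\omega=\pm1$, $A>0$, and let $m$ be a probability density on $\R^{2d}$.
\begin{itemize}
\item[(i)] Let the initial configuration have a law $F_N$ with $H(F_N\,|\,m^{\otimes N})\leq C'N$ for some constant $C'$. Assume that $\mu_N^0$ converges in probability to a probability density $f^0$. Then for every $\gamma>0$
\[
\PP\bigl(\{\dist(\eta_N,\Sol_A(f^0))>\gamma\}\cap\mathcal B_{N,A}\bigr)\to0 .
\]
\item[(ii)] Let the $z_i$ be independent with law $m$. Then, for every narrowly closed set $\mathcal F$ of probability measures on $\Gamma$,
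\[
\limsup_{N\to\infty}\frac1N\log\PP\bigl(\{\eta_N\in\mathcal F\}\cap\mathcal B_{N,A}\bigr)\leq-\inf\bigl\{H(f^0\,|\,m):\ \mathcal F\cap\Sol_A(f^0)\neq\emptyset\bigr\}.
\]
In particular the left-hand side is $-\infty$ if $\mathcal F$ contains no Lagrangian solution.
\end{itemize}
\end{theorem}

\begin{proof}
For (i), assume that the probability exceeds some $c>0$ along a subsequence. The entropy inequality gives
\[
F_N(\Omega_N^c)\leq\frac{H(F_N\,|\,m^{\otimes N})+\log2}{LN},
\]
which is less than $c/2$ if $L$ is large enough. There are also $r_N\to0$ such that $\dist(\mu_N^0,f^0)\leq r_N$ with probability tending to $1$. Along the subsequence we can therefore pick configurations in $\Omega_N\cap\mathcal B_{N,A}$ such that $\mu_N^0\to f^0$ and $\dist(\eta_N,\Sol_A(f^0))>\gamma$. This contradicts Theorem \ref{compactness}.

For (ii), let $L>0$ be smaller than the infimum. The set $\mathcal K$ of densities with $H(\cdot\,|\,m)\leq L$ is narrowly compact. We claim that for some $r>0$ and all large $N$, every configuration in $\Omega_N\cap\mathcal B_{N,A}$ with $\eta_N\in\mathcal F$ satisfies $\dist(\mu_N^0,\mathcal K)\geq r$. Otherwise Theorem \ref{compactness} would produce an element of $\mathcal F\cap\Sol_A(f^0)$ with $f^0\in\mathcal K$, against the choice of $L$. By Sanov's theorem \cite[Theorem 6.2.10]{DZ}, the event $\{\dist(\mu_N^0,\mathcal K)\geq r\}$ has probability at most $e^{-LN+o(N)}$. Since $\PP(\Omega_N^c)\leq e^{-LN}$, the result follows by letting $L$ increase to the infimum.
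\end{proof}

\subsection{Propagation of chaos}

If the Lagrangian solution with datum $f^0$ is unique, the whole sequence converges in Theorem \ref{main}. We show, by a classical category argument, that this is the typical case.

Let $\mathcal X$ be the set of data allowed in Theorem \ref{main}. We give it the $L^1$ distance if $d=2$, and the distance
\[
\|(1+|v|^2)(f^0-g^0)\|_{L^1}+\|E_{f^0}-E_{g^0}\|_{L^2}
\]
if $d=3$. This space is complete. By truncation, mollification and normalization, the smooth compactly supported densities are dense in it.

\begin{theorem}\label{generic}
Under the assumptions of Theorem \ref{main} on $d$, $\omega$ and $\eps_N$, there is a dense $G_\delta$ subset of $\mathcal X$ whose elements $f^0$ have a unique Lagrangian solution $(f,Z)$. For these data $\eta_N\to Z_\#f^0$ almost surely. For each fixed $k$, the joint law of the first $k$ trajectories converges narrowly to $(Z_\#f^0)^{\otimes k}$.
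\end{theorem}

\begin{proof}
Let $g^0\in\mathcal X$ be smooth and compactly supported. It launches a $C^1$ solution $g$ with compact support on $[0,T]$, by \cite{UO,Ho} for $d=2$ and \cite{Pf} for $d=3$. Let $E_g$ be its field, and let $(f,Z)$ be any Lagrangian solution. Along a.e. trajectory of $Z$,
\[
\frac d{dt}\,g(t,Z)=\bigl((E-E_g)\cdot\nabla_vg\bigr)(t,Z).
\]
Since $\nabla_vg$ is bounded with compact support, \eqref{field} and property (2) give
\[
\|g(t,Z(t,\cdot))-g^0\|_{L^1}\leq C_g\int_0^t\|f(s)-g(s)\|_{L^1}\,ds .
\]
By (2) again, $\int_Af(t)\leq\int_Ag(t)+\|f^0-g(t,Z(t,\cdot))\|_{L^1}$ for all Borel sets $A$. We take $A=\{f(t)>g(t)\}$ and use that the two masses are equal. Gronwall's lemma then yields
\[
\sup_{t\leq T}\|f(t)-g(t)\|_{L^1}\leq C_g'\|f^0-g^0\|_{L^1}.
\]

Let $\mathcal O_j$ be the set of $f^0\in\mathcal X$ such that $C_g'\|f^0-g^0\|_{L^1}<1/j$ for some such $g^0$. It is open and dense, so $\bigcap_j\mathcal O_j$ is a dense $G_\delta$. For $f^0$ in this set, any two Lagrangian solutions are at distance at most $2/j$ for all $j$. They have the same $f$, hence the same flow by Proposition \ref{limitflow}. Theorem \ref{main} now gives existence and the convergence of $\eta_N$. The last assertion follows from exchangeability \cite[Proposition 2.2]{Sz}.
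\end{proof}

We close with the limits of the method. Theorem \ref{key} uses no equation for $\rho$, which is why it applies to solutions with no regularity. This is also why the proof stops at the distance $N^{-1/d}$. An arbitrary history can keep a charge $1/N$ at distance $\eps$ from each sample point. The resulting force has size $1/(N\eps^{d-1})$, and it exceeds the precision $\eps$ required in \eqref{track} once $N\eps^d$ is small. Smaller cutoffs, and point particles in particular, are therefore not covered. For $d=3$ and $\omega=-1$, we do not know whether the event $\mathcal B_{N,A}$ in Theorem \ref{correlated} has probability close to one for large $A$.

\end{document}
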